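\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Cluster algebras and coverings of webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

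\begin{abstract}
We settle the conjecture of Fomin and Pylyavskyy which describes the cluster variables of the Grassmannian $\Gr(3,n)$ by trees. One half is true: every cluster variable is the invariant of a tree. The other half is false: for $n\ge 10$ there is an irreducible web invariant which is given by a tree and is not a cluster variable. Both follow from an estimate of supports, analogous to Nakajima's estimate of singular supports, which applies to all finite coverings of a web.
\end{abstract}

\subjclass[2020]{Primary 13F60; Secondary 14M15, 15A72}
\maketitle

\section*{Introduction}

In \cite{FP}, Fomin and Pylyavskyy proposed a description of all cluster variables in the homogeneous coordinate ring $A$ of $\Gr(3,n)$. This is the ring of $\SL_3$-invariants of $n$ vectors, and it is spanned by invariants of tensor diagrams. Two kinds of diagrams are singled out. Non-elliptic webs are planar, and their invariants form Kuperberg's base \cite{Ku}. Trees need not be planar. Their invariants are the expressions built from the vectors by iterated cross products and one pairing, without any sum. The conjecture \cite[Conj.~10.1]{FP} says that a web invariant is a cluster monomial if and only if it is also the invariant of a forest. In particular, an irreducible one should be a cluster variable if and only if it is the invariant of a tree. (We count frozen variables as cluster variables.)

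For $n\le 8$ there are only finitely many cluster variables. Planar trees were shown to give cluster variables in \cite{FP}. Fraser \cite{Fr} proved that every cluster variable for $n=9$ is given by a web and by a tree. His proof depends on the finite mutation type of $\Gr(3,9)$, and as far as we know neither implication of the conjecture was decided for any $n\ge10$. We decide both.

\begin{TheoremA}
For every $n$, each cluster variable of $A$ is the invariant of a tree. Hence each cluster monomial is the invariant of a forest.
\end{TheoremA}

\begin{TheoremB}
For $n\ge10$, there is an irreducible polynomial in $A$ which is the invariant of a tree and of a non-elliptic web, and is not a scalar multiple of a cluster monomial.
\end{TheoremB}

Theorem A also holds for the rings of invariants of vectors and covectors considered in \cite{FP}; see \S\ref{ss:cov}. By a theorem of Sturmfels-Whiteley \cite{SW}, any multihomogeneous integral polynomial in the Pl\"ucker coordinates is given by a tree after multiplication by a suitable monomial in them. Theorem A says that cluster variables need no multiplier. We do not decide the algorithmic criterion of \cite[\S10]{FP}, which allows only the forests obtained from the web by `arborization' moves.

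Our method resembles an argument in Nakajima's paper \cite{Na}. In order to show that a product of dual canonical base elements is a single base element, he proposes to forget multiplicities. An estimate of singular supports \cite[Th.~3.2]{Na} restricts the components of a lagrangian variety which can contribute to the product, and for a cluster monomial only one contribution should be left \cite[\S4(ii)]{Na}. We work with webs, which also index the components of a lagrangian variety. The analog of the inclusion of singular supports is an inequality between crossing numbers, so that no sheaves are needed.

The new point is that such an estimate applies to more than products. The power $[W]^m$ of a web invariant comes from the trivial $m$-fold covering of $W$, and the estimate does not see how the sheets are glued. For a cluster monomial we therefore obtain
\[
 [\widetilde W]=[W]^m\quad\text{for \emph{every} $m$-fold covering $\widetilde W\to W$.}
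\]
By the Hilbert-Mumford theorem, this identity allows us to untie the cycles of $W$, which gives Theorem A. It fails for a double covering of the web in Theorem B. On the way we show that cluster monomials are web invariants.

Several ingredients are borrowed. Asymmetric crossing numbers of webs are studied by Shen-Sun-Weng \cite{SSW}, and Le \cite{Le} compares valuations of invariants with lengths of networks in a building. Our induction on mutations, with its auxiliary monomials $P_u$, follows Qin \cite{Qin}. Coverings and orbit closures of tensor networks are used for other purposes in \cite{Vo} and \cite{AMN}.

Here is the plan. Section~1 recalls webs and cluster algebras. Section~2 proves the estimate. Section~3 deduces the identity for coverings. Theorem A is proved in Section~4, and Theorem B in Section~5.

\section{Preliminaries}

\subsection{Tensor diagrams and webs}

Let $V=\C^3$ and $A=\C[V^n]^{\SL(V)}$. It is graded by the multidegree $(d_1,\dots,d_n)$ in the vectors $v_1,\dots,v_n$. Put $\Delta_{ijk}=\det(v_i,v_j,v_k)$. For $n\le5$ all cluster variables are of this form, so we may assume $n\ge6$. The cross product of two vectors is a covector, and vice versa. For $u\in V^*$ and $a,p,q\in V$ we have
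\begin{gather}
 u\times(p\times q)=u(q)\,p-u(p)\,q,\label{eq:cross}\\
 (a\times p)\times(a\times q)=\det(a,p,q)\,a.\label{eq:same}
\end{gather}

A \emph{diagram} is a finite bipartite graph with black and white vertices. Each vertex is either trivalent, with a cyclic order of its edges, or univalent and black, with a label in $\{1,\dots,n\}$. An edge at a univalent vertex is a \emph{leg}. (In \cite{FP} the univalent vertices with equal labels are identified, and our graph is called the unclasping.) Edges are oriented from black to white. We put $v_j$ at each vertex labeled $j$, the determinant at each white vertex, and the dual determinant at each trivalent black vertex. Contraction along the edges gives the invariant $[D]\in A$ of the diagram $D$. In coordinates it is a signed sum of monomials over the \emph{colorings} of $D$, that is, assignments of $1,2,3$ to the edges with three different colors at each trivalent vertex. Reversing one cyclic order changes the sign of $[D]$. A finite covering of $D$ inherits the labels and cyclic orders, so it is again a diagram.

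A \emph{web} is a diagram embedded in a disk, with the univalent vertices on the boundary circle in the clockwise order of their labels. It is \emph{non-elliptic} if every face which does not touch the circle has at least six sides, and no vertex carries two legs with the same label. (In the latter case the invariant vanishes.) The invariants of non-elliptic webs form a base $\B$ of $A$; see \cite{Ku} and \cite[\S5]{FP}. We regard elements of $\B$ up to sign and identify them with their webs. The set of webs occurring in the expansion of $f\in A$ is denoted by $\Supp f$.

The expansion is computed by the following local relations, valid up to signs. A crossing of two edges is a combination of two planar diagrams, by \eqref{eq:cross}. A closed component is a scalar. A bigon face is twice an edge. A square face is the sum of the two diagrams obtained by erasing a pair of opposite sides.

\begin{Lemma}\label{lem:ladder}
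Let $n\ge3$, $W\in\B$ and $\Delta=\Delta_{i-1,i,i+1}$, with indices modulo $n$. Then $\Delta W\in\B$. This web has a vertex with legs $i-1$, $i$ and a vertex with legs $i$, $i+1$. If $\widetilde W$ is an $m$-fold covering of $W$, then $\pm\Delta^m[\widetilde W]$ is the invariant of an $m$-fold covering of $\Delta W$.
\end{Lemma}

\begin{proof}
Let $d$ be the number of legs labeled $i$. Along the boundary draw a path $w_0,b_1,w_1,\dots,b_d,w_d$ with $w_s$ white and $b_s$ black. Attach the $d$ legs to $b_1,\dots,b_d$ instead of the boundary. Give each $w_s$ a new leg $i$, and give $w_0$ a leg $i-1$ and $w_d$ a leg $i+1$. By \eqref{eq:same} the added part is the tensor $\pm\Delta\, v_i^{\otimes d}$. A new interior face has at least three old vertices and three new ones. Finally, a covering of $W$ extends trivially over the added part.
\end{proof}

\subsection{Weights of paths}\label{ss:paths}

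Let $\gamma$ be an oriented path transversal to a web $W$. A crossing is \emph{positive} if $\gamma$ crosses the oriented edge in the same way as the clockwise boundary circle crosses a leg, and \emph{negative} otherwise. If there are $a$ positive and $b$ negative crossings, the \emph{weight} of $\gamma$ is the dominant weight $\nu=a\varpi_1+b\varpi_2$ of $\SL_3$. We write weights as triples with sum zero, and order them by dominance. The \emph{cost} of $\gamma$ is
\[
 -\nu_3=(a+2b)/3.
\]
The reversed path has cost $\nu_1$.

We use the following consequence of Kuperberg's theorem on clasped webs \cite[\S6]{Ku}, in which legs of both orientations are allowed. Take a web in a disk whose interior faces have at least six sides, and divide the boundary circle into arcs. Suppose that no arc can be replaced by a path in the disk with the same ends and strictly smaller weight. Then the tensor product of the irreducible representations $V_\nu$, over the weights $\nu$ of the clockwise arcs, has a nonzero invariant.

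\subsection{Webs and lagrangian subvarieties}\label{ss:lag}

Let $W\in\B$ have $3\ell$ legs. Let $R_j$ be the face which contains the boundary between the legs with labels $\le j$ and those with labels $>j$, so that $R_0=R_n$. The growth algorithm of Khovanov-Kuperberg \cite{KK} (see also \cite[\S5]{FKK}) gives a coloring $\kappa_W$ with the following properties.
\begin{enumerate}
\item[(a)] Every face lies on a path from $R_0$ to a boundary face whose positive crossings all have color $1$ and whose negative crossings all have color $3$.
\item[(b)] The labels and colors of the legs determine $W$. If the color increases from one leg to the next, the two legs are attached to the same vertex.
\end{enumerate}
So the colors weakly decrease along legs with the same label. Let $\lambda^j=(\lambda^j_1,\lambda^j_2,\lambda^j_3)$ count the colors on the legs with labels $\le j$. By (a) it is a partition, as is the count for any initial sequence of legs. A path as in (a) from $R_0$ to $R_j$ has weight $\lambda^j$ modulo $(1,1,1)$.

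Let $\cO=\C[[\pi]]$ and $K=\C((\pi))$. The chains of lattices
\[
 \cO^3=M_0\subset M_1\subset\dots\subset M_{3\ell}=\pi^{-\ell}\cO^3,\qquad \dim M_s/M_{s-1}=1,
\]
form a Springer fiber, which is the lagrangian subvariety of a quiver variety. Those for which the Jordan type of $M_s/M_0$ counts the colors of the first $s$ legs, for all $s$, are dense in one irreducible component. Fontaine-Kamnitzer-Kuperberg \cite[\S5]{FKK} show that each such chain extends from the boundary faces to all faces of $W$. This means that every face receives a homothety class of lattices, and that a positive crossing leads from the class of $L$ to the class of some $L'\supset L$ with $\dim L'/L=1$.

Write $L_j$ for the member of the chain at $R_j$. We can choose the chain so that
\begin{equation}\label{eq:cyclic}
 L_j/L_{j-1}\ \text{is a cyclic $\cO$-module for every $j$}.
\end{equation}
Indeed, put $\lambda=\lambda^{j-1}$ and take a base $e_1,e_2,e_3$ of $L_{j-1}$ such that the $\pi^{\lambda_i}e_i$ span $L_0$. Let $n_i$ legs labeled $j$ have color $i$. As the colors decrease, we have $\lambda_3+n_3\le\lambda_2$ and $\lambda_2+n_2\le\lambda_1$. Then the lattices
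\[
 L_{j-1}+\cO\,\pi^{-s}(e_3+\pi^{n_3}e_2+\pi^{n_2+n_3}e_1),\qquad 1\le s\le d_j,
\]
have the required types, as one reads off from the orders of the coordinates and the $2\times2$ minors of the generators.

\subsection{The cluster algebra}\label{ss:cluster}

Scott \cite{Sc} gave $A$ the structure of a skew-symmetric cluster algebra with frozen variables $\Delta_{i-1,i,i+1}$. A seed $t$ consists of $r=3n-8$ variables $x_1,\dots,x_r$, including the frozen ones, and of the columns $b_k\in\Z^r$ of the exchange matrix, for $k$ mutable. Put $b_k^\pm=[\pm b_k]_+$, where $[\ ]_+$ is the positive part. The exchange relation for $t'=\mu_kt$ is
\[
 x_kx_k'=x^{b_k^+}+x^{b_k^-}.
\]
Let $\Phi_\pm$ be the involution of $\Z^r$ which sends the unit vector $e_k$ to $b_k^\pm-e_k$ and fixes the other ones. Then
\begin{equation}\label{eq:mut}
 \Phi_+u-\Phi_-u=u_kb_k,\qquad b_k'=-b_k,\qquad b_l'=\Phi_\pm b_l\ \text{ if $l\ne k$ and $\pm(b_l)_k\ge0$}.
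\end{equation}

Our initial seed $t_0$ has the variables
\[
 p_j=\Delta_{j,n-1,n},\qquad q_j=\Delta_{j-1,j,n},\qquad f_j=\Delta_{j-2,j-1,j},
\]
where $p_{n-2}=q_{n-1}=f_n$. The mutable ones are $p_2,\dots,p_{n-3}$ and $q_3,\dots,q_{n-2}$. The monomials $x^{b_k}$ attached to $p_j$ and $q_j$ are, respectively,
\begin{equation}\label{eq:yhat}
 \frac{p_{j-1}q_{j+1}}{p_{j+1}q_j},\qquad \frac{f_{j+1}q_{j-1}p_j}{f_jq_{j+1}p_{j-1}}.
\end{equation}
Rotations of the labels permute the seeds. So does the reflection $j\mapsto n+1-j$, if we also change the sign of the exchange matrix. We denote the reflection by a bar.

Write $u\preceq u'$ if $u'-u\in\sum_k\Z_{\ge0}b_k$. We need three general facts.
\begin{enumerate}
\item[(C1)] Cluster variables are multihomogeneous, and are irreducible in $A$ \cite{GLS}. Hence they are irreducible polynomials.
\item[(C2)] The Laurent expansion of a cluster variable in $t$ has a highest term $x^g$ for $\preceq$, with coefficient $1$. Its highest exponent in $t'$ is $\phi(g)$, where $\phi=\Phi_-$ on $\{u_k\ge0\}$ and $\phi=\Phi_+$ on $\{u_k\le0\}$ \cite{FZ,DWZ}.
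\item[(C3)] Call a seed $t^+$ a \emph{partner} of $t$ if its mutable variables can be numbered so that the highest exponent of the $j$-th one in $t$ is $-e_j$, up to frozen coordinates. Then $\mu_kt^+$ is a partner of $\mu_kt$ \cite{Mu}, \cite[\S5]{Qin}.
\end{enumerate}

\section{Supports under products and coverings}

\subsection{The statement}

Let $W\in\B$. Draw another diagram $D$ in the same disk, transversally to $W$ and possibly with self-crossings. Its legs labeled $j$ are required to end in $R_j$, between the legs of $W$ with labels $\le j$ and those with labels $>j$. The \emph{cost} of the drawing is the sum of the costs of the edges of $D$. For $N\in\B$, let $c(W,N)$ be the least cost of an embedded drawing isotopic to $N$.

\begin{Theorem}\label{thm:est}
If $D$ has a drawing of cost $c$, then
\[
 \Supp\,[D]\subset\{Z\in\B\mid c(W,Z)\le c\}.
\]
\end{Theorem}

We can superpose two webs, and we can draw an $m$-fold covering $\widetilde N$ in a thin neighborhood of $N$. Therefore
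\begin{equation}\label{eq:raw}
\begin{aligned}
 c(W,Z)&\le c(W,N_1)+c(W,N_2)&&\text{for $Z\in\Supp(N_1N_2)$},\\
 c(W,Z)&\le m\,c(W,N)&&\text{for $Z\in\Supp\,[\widetilde N]$}.
\end{aligned}
\end{equation}
Exchanging the two webs reverses both the signs of the crossings and the order of their legs with equal labels, and so does a reflection of the disk. Hence $c(W,N)=c(\bar N,\bar W)$, and the same estimates hold in the first argument.

\subsection{Proof}

We resolve the self-crossings of $D$ away from $W$, which does not change the cost. It is then enough to perform each reduction of a planar diagram without increasing the cost. This is clear for the removal of a closed component. A bigon with sides $e$, $e'$ is replaced by its cheaper side $e$, traversed backwards. This costs at most twice as much as $e$, hence at most as much as $e$ and $e'$ together.

Consider a square face with vertices $b_1,w_1,b_2,w_2$. Let $\nu^{ij}$ be the weight of the side from $b_i$ to $w_j$. If a side can be replaced by a path in the square of strictly smaller weight, we do so and pass to the smaller square. This does not increase the cost, and it stops after finitely many steps. We then apply \S\ref{ss:paths} to the part of $W$ in the square. It shows that $V_{\nu^{11}}\otimes V_{\nu^{22}}$ and $V_{\nu^{12}}\otimes V_{\nu^{21}}$ have a common constituent $V_\mu$. Weyl's inequalities for the two products give
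\[
 \nu^{12}_3+\nu^{21}_3\le\mu_3\le\nu^{11}_2+\nu^{22}_2 .
\]
As weights have sum zero, this says that $\nu^{11}_1+\nu_1^{22}\le-\sum_{i,j}\nu_3^{ij}$. The right hand side is the cost of the square. The left hand side is the cost of the two reversed sides $w_1\to b_1$, $w_2\to b_2$, which replace it in one term of the relation. The other term is symmetric.\qed

\subsection{The initial seed}

For a Laurent monomial $M$ in the coordinates of the vectors, let $\lambda^j_i(M)$ be its degree in the $i$-th coordinates of $v_1,\dots,v_j$. Write $M\le M'$ if the multidegrees agree and $\lambda^j(M)\le\lambda^j(M')$ in the dominance order for all $j$. For $W\in\B$, let $M_W$ be the monomial of the coloring $\kappa_W$ and let $\varepsilon=\pm1$ be its sign. By \S\ref{ss:lag}(b), $M_W$ determines $W$.

\begin{Lemma}\label{lem:lead}
For an $m$-fold covering $\widetilde W$ of $W$, we have
\[
 [\widetilde W]=\varepsilon^mM_W^m+(\text{smaller monomials}).
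\]
\end{Lemma}

\begin{proof}
Take a coloring of $\widetilde W$. Attach to each edge of $W$ the vector in $\R^3/\R(1,1,1)$ which counts the colors of its lifts. These add up to zero at each trivalent vertex. So their signed sum along a path from $R_0$ defines a height $h(R)$ for each face $R$. Let $h_0$ be the height for the lift of $\kappa_W$. Along a path as in (a), each increment of $h$ is at most that of $h_0$. Hence $h\le h_0$, and the monomial of the coloring is at most $M_W^m$.

Suppose it is equal to $M_W^m$. Then $h=h_0$ at each $R_j$. Between $R_{j-1}$ and $R_j$ the lift of $\kappa_W$ arranges the colors in decreasing order, which makes the heights as small as possible. So $h=h_0$ on all boundary faces, and by (a) on all faces. Thus the coloring is the lift of $\kappa_W$.
\end{proof}

\begin{Proposition}\label{prop:base}
For the seed $t_0$ the following hold.
\begin{enumerate}
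\item Every monomial $x^a$, $a\in\Z^r_{\ge0}$, belongs to $\B$.
\item The $b_k$ form a base of the lattice of exponents of multidegree zero. Every $W\in\B$ has a highest term $\pm x^{g(W)}$, and $g$ is injective.
\item We have $c(W,x^a)=H(g(W),a)$ for a bilinear form $H$ such that
\begin{equation}\label{eq:compat}
 H(b_k,a)=a_k,\qquad H(u,b_k)=-u_k\qquad\text{for all mutable $k$}.
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The vector $v_1$ occurs only in frozen variables. The variables without $v_1$ form the seed of the same shape for $v_2,\dots,v_n$. Use Lemma~\ref{lem:ladder} and induction on $n$.

(2) The largest monomial of $\Delta_{ijk}$, $i<j<k$, is its diagonal term. For the variables of $t_0$ these terms are multiplicatively independent, as one sees by looking in turn at the third, second and first coordinates. Let $M(u)$ be the product of diagonal terms corresponding to $x^u$, and $\lambda^j(u)=\lambda^j(M(u))$. For the first ratio in \eqref{eq:yhat} we have $\lambda^j=(1,-1,0)$, and for the second $\lambda^j=(0,1,-1)$. In both cases $\lambda^i=0$ for $i\ne j$. If $p_j$ is not a mutable variable, $\lambda_1^j(u)$ is determined by the multidegree, and likewise for $q_j$ and $\lambda_3^j(u)$. This proves the first assertion, and shows that $u\preceq u'$ if and only if $M(u)\le M(u')$.

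Clear the denominator in the Laurent expansion of $W$. If $u$ is a maximal exponent, the monomial $M(u)$ cannot cancel and is maximal. So the remaining assertions follow from Lemma~\ref{lem:lead} with $m=1$.

(3) Attach lattices to the faces of $W$ as in \S\ref{ss:lag}, subject to \eqref{eq:cyclic}. For a lattice $L$ with $\bigwedge^3L=\pi^{-e}\bigwedge^3\cO^3$, consider the logarithmic norm
\[
 \|v\|_L=\min\{s\mid\pi^sv\in L\}+e/3 .
\]
It depends only on the homothety class. The determinant and its dual have norm $0$. The identity map of $K^3$ has norm at most $1/3$ across a positive crossing, and at most $2/3$ across a negative one. Norms are subadditive under contraction. Hence, for $v_j\in L_j$ and $N\in\B$, the order of the pole of $[N](v)$ is at most
\begin{equation}\label{eq:pole}
 c(W,N)+\tfrac13\sum_jd_j(N)\,|\lambda^j|.
\end{equation}

By \eqref{eq:cyclic} we have $L_{j-1}\wedge L_j=\bigwedge^2L_j$ and $\bigwedge^2L_{j-1}\wedge L_j=\bigwedge^3L_j$. So for generic $v_j\in L_j$ the pole order $\delta_I$ of a variable $\Delta_I$ of $t_0$ is as in the second column below.
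\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
 \Delta_I&\delta_I&\text{face}&\text{cost}\\ \hline
 p_j&\lambda_1^j+2\ell&R_n&\lambda_1^j+(d_n-|\lambda^j|)/3\\
 q_j&\lambda_1^j+\lambda_2^j+\ell&R_j&(d_j+|\lambda^j|)/3-\lambda_3^j\\
 f_j&|\lambda^j|&R_j&(d_{j-1}+2d_j)/3
\end{array}
\]
Draw the tripod $\Delta_I$ with its white vertex in the face of the third column. The leg $j$ of $p_j$ and the leg $n$ of $q_j$ follow a path as in (a) between $R_0$ and $R_j$. All other legs follow the boundary clockwise. This gives the last column, which in each case equals
\[
 h_I=\delta_I-\tfrac13\sum_{i\in I}|\lambda^i|.
\]
Now $c(W,x^a)\le\sum a_Ih_I$ by Theorem~\ref{thm:est}, and the opposite inequality is \eqref{eq:pole}.

Since $\lambda^j=\lambda^j(g(W))$, each $h_I$ is a linear form in $g(W)$, and this defines $H$. The first equality in \eqref{eq:compat} follows from the values of $\lambda^i(b_k)$ found in (2). Let $n_{j,i}$ be the exponent of the $i$-th coordinate of $v_j$ in $M(u)$. Substituting \eqref{eq:yhat} into the table, we find that $H(u,b_k)$ is $n_{j+1,2}-n_{j,1}$ for $x_k=p_j$, and $n_{j+1,3}-n_{j,2}$ for $x_k=q_j$. Both are equal to $-u_k$.
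\end{proof}

By \eqref{eq:mut}, the first assertion of (2) holds for every seed.

\subsection{Frozen variables}

Let $A^\circ$ be the localization of $A$ at the frozen variables. By Lemma~\ref{lem:ladder}, the products of elements of $\B$ with Laurent monomials in the frozen variables form a base $\B^\circ$ of $A^\circ$.

Let $F$, $G$ be monomials in the frozen variables. By Proposition~\ref{prop:base}, $c(W,G)$ is a biadditive function of $G$ and of the multidegree of $W$. By reflection the same is true of $c(F,N)$. We extend these two functions biadditively to Laurent monomials and to $\B^\circ$. For $W,N\in\B^\circ$ put
\[
 \la W,N\ra=\inf_{F,G}\bigl(c(FW,GN)-c(F,N)-c(W,G)-c(F,G)\bigr),
\]
where $F$, $G$ run over the frozen Laurent monomials with $FW,GN\in\B$. We allow the value $-\infty$. By \eqref{eq:raw} the expression weakly decreases when $F$ or $G$ is multiplied by a frozen variable, so the infimum is a limit. For nonzero $f\in A^\circ$ we set
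\[
 \la f,N\ra=\max_{Z\in\Supp f}\la Z,N\ra,\qquad \la W,f\ra=\max_{Z\in\Supp f}\la W,Z\ra .
\]
Passing to the limit in \eqref{eq:raw}, with the help of Lemma~\ref{lem:ladder}, we obtain
\begin{equation}\label{eq:est}
 \la ff',N\ra\le\la f,N\ra+\la f',N\ra,\qquad \la[\widetilde W],N\ra\le m\la W,N\ra .
\end{equation}
The first inequality is an equality if $f'$ is a frozen Laurent monomial. We still have $\la W,N\ra=\la\bar N,\bar W\ra$, so the same holds in the second argument. By bilinearity, Proposition~\ref{prop:base}(3) holds with $\la\ ,\ \ra$ in place of $c$.

\section{Cluster monomials and coverings}

\subsection{The statement}

\begin{Theorem}\label{thm:cover}
Every cluster monomial is, up to sign, the invariant of a non-elliptic web $W$, and $[\widetilde W]=[W]^m$ for every $m$-fold covering $\widetilde W$ of $W$.
\end{Theorem}

We prove this by carrying Proposition~\ref{prop:base} along mutations. Call a seed $t$ \emph{good} if it satisfies the following.
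\begin{enumerate}
\item[(G1)] Every monomial $x^a$, $a\in\Z^r_{\ge0}$, belongs to $\B$.
\item[(G2)] Every $W\in\B^\circ$ has a highest term $\pm x^{g(W)}$, and $g$ is injective.
\item[(G3)] We have $\la W,x^a\ra=H(g(W),a)$ for a bilinear form $H$ with \eqref{eq:compat}.
\end{enumerate}
The seed $t_0$ and its rotations are good.

Let $t$ be good. For exponents of the same multidegree, \eqref{eq:compat} gives
\begin{equation}\label{eq:order}
 u\preceq u'\iff H(u,e_j)\le H(u',e_j)\ \text{for all mutable $j$}.
\end{equation}
By (G2), the maximal exponents in the Laurent expansion of $f\in A^\circ$ are the maximal elements of $g(\Supp f)$. Hence
\begin{equation}\label{eq:val}
 \la f,x_j\ra=\max\{H(u,e_j)\mid\text{$x^u$ occurs in $f$}\}.
\end{equation}
In particular, $\la\cdot,x_j\ra$ is additive on products. If instead $\bar t$ is good, we have the mirror statements for $t$: every $W$ has a lowest term, which determines it, and $\la x_j,\cdot\ra$ is additive on products.

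\subsection{Mutation}

Let $t'=\mu_kt$, and denote its monomials by $x'^a$.

\begin{Lemma}\label{lem:one}
If $t$ and $\bar t$ are good, then $t'$ satisfies \textup{(G1)}.
\end{Lemma}

\begin{proof}
We have $x'^a=x^u(1+x^{-b_k})^{a_k}$ with $u_k=-a_k$. Let $W\in\Supp x'^a$. Its highest exponent is $\preceq u$ and its lowest exponent is $\succeq u-a_kb_k$. As the $b_l$ are linearly independent, $W=x^uP(x^{-b_k})$ for a polynomial $P(z)$ of degree at most $a_k$. Since $W$ is a Laurent polynomial in $t'$ as well, $(1+z)^{a_k}$ divides $P(z)$. So $W$ is proportional to $x'^a$, and the factor is $\pm1$ by (G2).
\end{proof}

\begin{Lemma}\label{lem:two}
Suppose that $t$ is good, that $t'$ satisfies \textup{(G1)}, and that $t$ has a partner $t^+$. Suppose also that every variable $U$ of $t$ and of $t^+$ belongs to $\B$, and that $\la U,\cdot\ra$ is additive on products. Then $t'$ is good.
\end{Lemma}

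\begin{proof}
Put $H'(u,a)=H(\Phi_\pm u,\Phi_\pm a)$. By \eqref{eq:mut} and \eqref{eq:compat} the two signs give the same form. It satisfies \eqref{eq:compat} for $t'$. This is immediate for the column $b_k'$. For $l\ne k$, choose the sign so that $b_l'=\Phi_\pm b_l$. Then $(b_k^\pm)_l=0$ by skew-symmetry, so $\Phi_\pm$ preserves the $l$-th coordinate, and both equalities follow.

Next put
\[
 L(u)=\max\bigl(H(u,b_k^+),H(u,b_k^-)\bigr)-H(u,e_k)=H(u,b_k^+-e_k)+[u_k]_+ .
\]
Like $\phi$, this function is linear on each of the half-spaces $\pm u_k\ge0$. We have $H'(\phi u,e_k)=L(u)$ and $H'(\phi u,e_j)=H(u,e_j)$ for $j\ne k$. We claim that
\begin{equation}\label{eq:claim}
 \la W,x'^a\ra=H'(\phi g(W),a)\qquad(W\in\B^\circ,\ a\in\Z^r_{\ge0}).
\end{equation}

The product $x'^ax_k^{a_k}$ is a positive combination of monomials of $t$, which are base elements. Among them are the two with exponents $a-a_ke_k+a_kb_k^\pm$. So the estimate
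$\la W,x'^ax_k^{a_k}\ra\le\la W,x'^a\ra+a_k\la W,x_k\ra$
gives the inequality $\ge$ in \eqref{eq:claim}.

For the other inequality it is enough, by \eqref{eq:est}, to show that $\la W,x_k'\ra\le L(g(W))$. If $U$ is a variable of $t$ or $t^+$, we apply the additive function $\la U,\cdot\ra$ to the exchange relation and get $\la U,x_k'\ra=L(g(U))$. Let $U_j$ be the mutable variables of $t^+$. For $u\in\Z^r$ define
\[
 P_u=F\prod_{j\ \mathrm{mutable}}x_j^{[u_j]_+}U_j^{[-u_j]_+},
\]
where the frozen Laurent monomial $F$ is chosen so that the highest term is $x^u$. The highest exponents of the factors lie in one of the two half-spaces. Hence $\la P_u,x_k'\ra\le L(u)$ by \eqref{eq:est}. As $W\in\Supp P_{g(W)}$, this proves \eqref{eq:claim}.

It remains to show that the highest term of $W$ in $t'$ is $\pm x'^{\phi(u)}$, where $u=g(W)$. Since $\phi$ is bijective, (G2) and (G3) for $t'$ will follow. By (C2), the highest term of any $P_{u'}$ in $t'$ is $x'^{\phi(u')}$. Consider
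\[
 S=\{u'\preceq u\mid L(u')\le L(u)\}.
\]
For $u'\in S$ we have $g(\Supp P_{u'})\subset S$ by what we have just proved. We also have $\phi(u')\preceq\phi(u)$ in the order of $t'$, by \eqref{eq:order} for $H'$.

Define the \emph{depth} of $u-\sum n_lb_l$ as $\sum_{l\ne k}n_l$. Since $L(u'-b_k)=L(u')+1$, the set $S$ has only finitely many elements of each depth. So for any bound, successive subtraction of highest terms gives a finite expression
\[
 W=\pm P_u+\sum_{u'\in S\setminus\{u\}}c_{u'}P_{u'}+R,
\]
in which all exponents of $R$ have depth beyond the bound. Take the bound larger than the depths of the exponents of $W$. Up to a constant and a sign, the depth is the grading $\sum_{l\ne k}H(\cdot,e_l)$, with $l$ mutable. The exchange relation is homogeneous for it, so it also grades the Laurent polynomials in $t'$. We may thus discard the homogeneous components beyond the bound, including $R$, and read off the highest term of $W$ in $t'$.
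\end{proof}

\subsection{Proof}

We first show that $\bar t_0$ is good. Its mutable variables are the non-frozen ones among $\Delta_{1,j,j+1}$ and $\Delta_{1,2,j}$. It is a partner of $t_0$, since $p_j\Delta_{1,j+1,j+2}$ has the same diagonal term as $p_1f_{j+2}$, and $q_j\Delta_{1,2,j+1}$ has the same one as $q_2f_{j+1}$.

Put $q_j'=\Delta_{j-1,j,n-1}$, and mutate $t_0$ at $q_{n-2},q_{n-3},\dots,q_3$ in turn. The exchange relations are the three-term Pl\"ucker relations
\[
 q_jq_{j-1}'=f_jp_{j-1}+q_{j-1}q_j'.
\]
We get seeds $s_{n-2}=t_0,s_{n-3},\dots,s_2$, where $s_m$ consists of all $p_j$ and $f_j$, the $q_j$ with $j\le m$, and the $q_j'$ with $j\ge m$. The seed $s_2$ is a rotation of $\bar t_0$, so it satisfies (G1). For $m>2$ the vector $v_1$ occurs only in frozen variables of $s_m$, and the other variables form a seed of the same kind for $v_2,\dots,v_n$. So every $s_m$ satisfies (G1), by Lemma~\ref{lem:ladder} and induction on $n$.

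By (C3), partners of the $s_m$ are obtained from $\bar t_0$ by the mutations which replace $\Delta_{1,2,j+1}$ with $\Delta_{1,j,n}$, for $j=n-2,\dots,3$. The last one is a rotation of $t_0$. Each variable $U$ of the $s_m$ and their partners is a Pl\"ucker coordinate with two cyclically consecutive indices. It therefore belongs to a rotation of $\bar t_0$, and $\la U,\cdot\ra$ is additive because $t_0$ is good. By Lemma~\ref{lem:two}, all $s_m$ are good. Hence so is $\bar t_0$.

Let $\cT_0$ be the set of rotations of $t_0$ and $\bar t_0$, and $\cT_i$ the set of seeds obtained from $\cT_0$ by at most $i$ mutations. We have seen that every seed in $\cT_0$ has a partner in $\cT_0$. By (C3) the same holds for $\cT_i$, which is also stable under the reflection. If all seeds in $\cT_i$ are good, Lemmas~\ref{lem:one} and \ref{lem:two} show that all seeds in $\cT_{i+1}$ are good. Therefore every seed is good.

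Now let $W=x^a$ be a cluster monomial, and $\widetilde W$ an $m$-fold covering of its web. By \eqref{eq:est}, \eqref{eq:val} and \eqref{eq:order}, every exponent $u$ in the Laurent expansion of $[\widetilde W]$ satisfies $u\preceq ma$. The mirror statements give $u\succeq ma$. Thus $[\widetilde W]$ is a scalar multiple of $[W]^m$, and the scalar is $1$ by Lemma~\ref{lem:lead}.\qed

\section{Trees}

\subsection{The statement}

The web of a cluster variable is connected, by (C1). So Theorem A follows from Theorem~\ref{thm:cover} and the next result, in which planarity plays no role.

\begin{Theorem}\label{thm:tree}
Let $D$ be a connected diagram such that $x=[D]$ is an irreducible polynomial. Suppose that $[\widetilde D]=x^m$ for all $m$ and every $m$-fold covering $\widetilde D$. Then $x$ is the invariant of a tree.
\end{Theorem}

Let $\FF$ be an algebraic closure of the field of rational functions in $v_1,\dots,v_n$. In this section $V$ denotes $\FF^3$.

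\subsection{Markings}

A \emph{marking} of a diagram assigns to each edge $e$ subspaces $P_e\subset Q_e\subset V$ with $\dim Q_e/P_e=1$, subject to three conditions.
\begin{enumerate}
\item At a white vertex with edges $e_1,e_2,e_3$, the determinant on $Q_{e_1}\otimes Q_{e_2}\otimes Q_{e_3}$ factors through a nonzero form on $\bigotimes Q_{e_i}/P_{e_i}$.
\item At a trivalent black vertex the same holds for the dual determinant and the pairs $Q_e^\perp\subset P_e^\perp$.
\item For a leg $e$ labeled $j$ we have $v_j\in Q_e\setminus P_e$.
\end{enumerate}
Contracting the induced tensors on the lines $Q_e/P_e$, we get a nonzero element of $\FF$, the \emph{value} of the marking.

\begin{Lemma}\label{lem:mark}
Under the assumptions of Theorem~\ref{thm:tree}, $D$ has a marking with value $x$.
\end{Lemma}

\begin{proof}
Insert the vectors into the legs, and mark the legs by $0\subset\FF v_j$. For every other edge $e$ take a copy $V_e$ of $V$. Each white vertex now carries a tensor in $\bigotimes V_e^*$, and each trivalent black vertex a tensor in $\bigotimes V_e$. The group $\Gamma=\prod\GL(V_e)$ acts on the direct sum of these tensor spaces. Let $\tau$ be our point in it. Choose another point $\tau^0$ which consists of pure tensors and has the contraction $x$.

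A multihomogeneous invariant of $\Gamma$ has the same degree $m$ at all vertices, as $D$ is connected. By the first fundamental theorem for $\GL(V)$, these invariants are spanned by the contractions of $m$ copies of each vertex, with a permutation on each edge. These are the contractions along $m$-fold coverings. They take the value $x^m$ both at $\tau$ and at $\tau^0$. So the closed orbit in the closure of $\Gamma\tau$ lies in the closure of $\Gamma\tau^0$, and it consists of tuples of pure tensors. By the Hilbert-Mumford theorem \cite[Th.~1.4]{Ke}, some point $\tau^\infty$ of this orbit is the limit of $\tau$ under a one-parameter subgroup. In other words, there are $\Z$-gradings of the $V_e$ for which $\tau$ has only components of nonnegative weight, and its component of weight zero is $\tau^\infty$.

The factors of $\tau^\infty$ on $e$ are a homogeneous vector $a_e$ and a homogeneous covector $\alpha_e$, and $\alpha_e(a_e)\ne0$ because $x\ne0$. The weights of the $a_e$ add up to zero at each vertex. We may therefore shift the gradings so that every $a_e$ has weight zero. Then we multiply all weights by a large integer and add $1$ on $\ker\alpha_e$. The limit is unchanged, and the weight zero part of $V_e$ is now $\FF a_e$. Put $P_e=V_e^{>0}$ and $Q_e=V_e^{\ge0}$.
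\end{proof}

\begin{Lemma}\label{lem:uncross}
For any marked diagram there is a marked diagram with the same multidegree and, up to sign, the same value, in which $\dim Q_e\in\{1,3\}$ for every edge and $\dim Q_e=1$ for every leg.
\end{Lemma}

\begin{proof}
Say that $(P',Q')$ \emph{enlarges} $(P,Q)$, and that $(P,Q)$ \emph{shrinks} $(P',Q')$, if $P\subset P'$, $Q\subset Q'$ and $Q\not\subset P'$. Shrinking preserves the condition at the white end of an edge, and enlarging preserves the one at the black end. Neither changes the value. In particular, a leg can always be shrunk to $(0,\FF v_j)$.

Let $e$ be an edge from a trivalent vertex $b$ to $w$ with $\dim Q_e=2$. Let $e_1,e_2$ be the other edges at $w$, and $e_1',e_2'$ those at $b$. We have $\det(Q_{e_1},P_e,Q_{e_2})=0$. If $Q_{e_1}$ and $Q_{e_2}$ have nonzero images in $V/P_e$, both lie in one plane $\Pi\supset P_e$, and $\Pi+Q_e=V$. Then $(P_e,Q_e)$ can be enlarged to $(\Pi,V)$ without violating the condition at $w$. Otherwise, after renumbering, the condition at $w$ gives
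\[
 Q_{e_1}=P_e,\qquad P_{e_2}=Q_{e_2}\cap Q_e .
\]
Dually, either we can shrink the pair on $e$, or
\[
 P_{e_2'}=Q_e,\qquad Q_{e_1'}=P_{e_1'}+P_e .
\]

Suppose that both displayed conditions hold. They imply $e_1\ne e_2'$ and $e_2\ne e_1'$. Delete $b$, $e$ and $w$. Join $e_1$ with $e_1'$ and mark the new edge by $(0,P_e)$. Join $e_2$ with $e_2'$ and mark the new edge by $(Q_e,V)$. The first pair is the old pair on $e_1$ and shrinks the one on $e_1'$. The second is the old pair on $e_2'$ and enlarges the one on $e_2$. So this is a marking. If a closed circle is produced, it contributes the factor $1$ to the value and we discard it.

Take $a_i\in Q_{e_i}$ and $\alpha_i\in P_{e_i'}^\perp$. The contribution of the deleted part to the value was
\[
 \pm(a_1\times a_2)(\alpha_1\times\alpha_2)=\pm\bigl(\alpha_1(a_1)\alpha_2(a_2)-\alpha_2(a_1)\alpha_1(a_2)\bigr).
\]
As $\alpha_2(a_1)=0$, this is up to sign the contribution of the two new edges. In every case the number of edges with $\dim Q_e=2$ has decreased.
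\end{proof}

\subsection{Proof}

For a vector or covector $z$, let $C_z$ be the map $\xi\mapsto z\times\xi$. It is not invertible, and $\bigwedge^2C_z=z\otimes z$ by \eqref{eq:same}. If $z_1,\dots,z_{2s}$ are alternately vectors and covectors, and $M=C_{z_{2s}}\cdots C_{z_1}$, it follows that
\begin{equation}\label{eq:wedge}
 \det M=0,\qquad \tr{\textstyle\bigwedge^2}M=\prod_{i\in\Z/2s}z_i\cdot z_{i+1},
\end{equation}
where the dot is the pairing.

Let $D'$ be the marked diagram obtained from Lemmas~\ref{lem:mark} and \ref{lem:uncross}. Direct an edge towards its white end if $\dim Q_e=1$, and towards its black end if $\dim Q_e=3$. A white vertex has at most one outgoing edge, because the form $\det(a,\cdot,\cdot)$ never has rank one on $V\times V$. The same holds for a black vertex. Therefore each connected component $E$ of $D'$ is either a tree directed towards a root, or a directed cycle with trees flowing into it. In either case it has legs. Let $\beta_E$ be the value of its marking, so that $x=\pm\prod\beta_E$.

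The marking on the outgoing edge of a vertex is given by the cross product of the incoming vectors or covectors. So if $E$ is a tree, $\beta_E=\pm[E]$. If $E$ has a cycle, let $z_1,\dots,z_{2s}$ be the vectors and covectors computed by the trees flowing into it. Then $\pm\beta_E$ is a nonzero eigenvalue of $M=C_{z_{2s}}\cdots C_{z_1}$. There are three cases.

If $s=1$, then $\beta_E=\pm z_1\cdot z_2$ by \eqref{eq:cross}. This is the invariant of a tree with the same legs as $E$.

If $s>1$ and $z_i\cdot z_{i+1}=0$ for some $i$, then $C_{z_{i+1}}C_{z_i}=\pm z_i\otimes z_{i+1}$ by \eqref{eq:cross}. So $M$ has rank one and $\beta_E=\pm\tr M$. This is again the invariant of a tree with the same legs as $E$, obtained by removing two adjacent vertices from the cycle and attaching their trees to the two loose ends.

In the remaining case $s>1$ and all $z_i\cdot z_{i+1}$ are nonzero. They have smaller degree than $x$, since they do not use all legs. By \eqref{eq:wedge} we have $\beta_E\beta_E'=\pm\prod z_i\cdot z_{i+1}$ for another eigenvalue $\beta_E'$ of $M$, which is integral over the polynomial ring $\C[v_1,\dots,v_n]$.

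Put $\beta_E'=1$ for all components not of this last kind. Then $x\prod\beta_E'$ is, up to sign, a product of nonzero invariants of trees. Thus $\prod\beta_E'$ is rational and integral, hence a polynomial. Being irreducible, $x$ divides one of these invariants of trees. Comparing degrees, we see that this tree uses all the legs. So $D'$ has a single component $E$, which is not of the last kind, and $x=\pm\beta_E$ is the invariant of a tree up to sign. The sign is adjusted by reversing a cyclic order.\qed

\subsection{Covectors}\label{ss:cov}

In \cite{FP} cluster structures are defined on rings of invariants of vectors and covectors, for any non-alternating cyclic order. Diagrams then have univalent vertices of both colors. It is shown in \cite[\S8]{FP} that substituting $v\times v'$ for a covector, with two new consecutive vectors $v$, $v'$, sends cluster variables to cluster variables.

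On a web with $d$ legs at this covector, the substitution attaches the triangular web of $\Delta_{123}^d$ along one of its sides. Indeed, applying the computation in Lemma~\ref{lem:ladder} row by row, we see that the attached part is $\pm(v\times v')^{\otimes d}$. As in that lemma, the result is non-elliptic. So the substitution embeds one web base into the other, and coverings extend trivially over the attached part. Hence the conclusion of Theorem~\ref{thm:cover} holds for the cluster variables of these rings. The proof of Theorem~\ref{thm:tree} applies with the dual conditions on covector legs. Thus Theorem A holds in this generality.

\section{A counterexample}

\subsection{The invariant}

Let $n\ge10$. Put
\[
 C=C_{v_8}C_{v_6\times v_7}C_{v_5}C_{v_3\times v_4}C_{v_2}\colon V\to V^*,\qquad p=(v_9\times v_{10})\times Cv_1,
\]
and
\[
 \Theta=(Cp)\cdot v_1 .
\]
By construction $\Theta$ is the invariant of a tree with $18$ legs. Theorem B is a consequence of the following.

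\begin{Theorem}
The polynomial $\Theta$ is irreducible, belongs to $\B$, and is not a scalar multiple of a cluster monomial.
\end{Theorem}

\subsection{Proof}

The map $C$ is given by a planar tree $T$ with two loose ends. It is a path of five vertices, the first one white. Attached to them on one side are the leg $2$, a vertex with legs $3,4$, the leg $5$, a vertex with legs $6,7$, and the leg $8$.

We double $T$. Every edge is replaced by two parallel edges. Each of the seven vertices is replaced by a \emph{star}: a center of the opposite color, joined to three corners of the original color. Each corner carries the two new edges which bound one of the three angles at the old vertex. Each loose end becomes an outer edge, on the side of the legs, and an inner edge.

We complete the double to a web $W$. The outer edge next to the legs $2$ becomes a leg $1$. The outer edge next to the legs $8$ ends at a new black vertex $b'$, which is joined to two new white vertices $w'$ and $w$. The vertex $w'$ has the legs $9$ and $10$. The vertex $w$ has a leg $1$ and is joined to a new black vertex $b$. Both inner edges end at $b$.

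The web $W$ has eight interior faces. Six lie between adjacent stars, and have three vertices from each. One passes through $b$ and the five inner corners. One passes through $b$, $w$, $b'$ and three vertices of the last star. All are hexagons. The vertices with two legs have the labels
\begin{equation}\label{eq:forks}
 \{1,2\},\quad\{3,4\},\quad\{6,7\},\quad\{9,10\}.
\end{equation}
So $W$ is non-elliptic.

If the two parallel edges on one side of a star receive the same vector $a$, then \eqref{eq:same} gives
\[
 \det(a\times\xi,\ \xi'\times\eta',\ \eta\times a)=\pm\det(a,\xi,\eta)\det(a,\xi',\eta').
\]
Thus the star can be replaced by two copies of the old vertex, and likewise for covectors. We apply this to the two stars off the path, and then to the five on it. The double of $T$ becomes two copies of $C$, one between the outer edges and one between the inner edges. Therefore $[W]=\pm\tr M$, where $M=C_{v_1\times p}C$. By \eqref{eq:cross},
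\[
 \tr M=(Cp)\cdot v_1-(Cv_1)\cdot p=\Theta,
\]
since $p$ is a cross product with $Cv_1$. Hence $\Theta\in\B$.

Let $\widetilde W$ be the double covering in which the sheets are exchanged over one inner edge at $b$. The same computation gives $[\widetilde W]=\tr M^2$. By \eqref{eq:wedge},
\[
 [W]^2-[\widetilde W]=\pm2\,\Delta_{234}\Delta_{345}\Delta_{567}\Delta_{678}\det(v_1,p,v_2)\det(v_1,p,v_8).
\]
We have $(Cv_1)\cdot v_1\ne0$, as it is the invariant of the non-elliptic web obtained from $T$ by labeling both loose ends $1$. So for general vectors, $p$ is a general point of a line in $\mathbb P(V)$ which misses $v_1$, and the last two determinants do not vanish. By Theorem~\ref{thm:cover}, no multiple of $\Theta$ is a cluster monomial.

It remains to prove irreducibility. Let $C^*$ be the transpose of $C$. Then
\[
 \Theta=\pm\det(v_9,v_{10},G),\qquad G=Cv_1\times C^*v_1 .
\]
If $\Theta$ is reducible, it has an irreducible factor $f$ which does not involve $v_9$. Then $f$ divides $v_{10}\times G$. Outside $\{G=0\}$ this covector vanishes only in codimension two, so $G$ vanishes on the hypersurface $\{f=0\}$.

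For general $v_2,\dots,v_8$, the map $C$ has the kernel $\C v_2$ and the image $v_8^\perp$, while $C^*$ has the kernel $\C v_8$ and the image $v_2^\perp$. So if $G=0$, then either $v_1$ is a multiple of $v_2$ or $v_8$, or
\[
 (Cv_1)\cdot v_2=0,\qquad (Cv_8)\cdot v_1=0 .
\]
These two linear conditions on $v_1$ are independent. In fact, the first holds at $v_2$ but not at $v_8$, and the second at $v_8$ but not at $v_2$, because
\[
 (Cv_8)\cdot v_2=\pm\Delta_{258}\det(v_2\times v_8,\ v_3\times v_4,\ v_6\times v_7)\ne0 .
\]
Thus $v_1$ lies on one of finitely many lines in $V$, and $f$ cannot involve $v_1$.

At a general point of $\{f=0\}$ we then have $v_2\times v_8\ne0$ and $C\xi\times C^*\xi=0$ for all $\xi$. If $C\ne0$, this makes $C\xi$ a multiple of $v_2\times v_8$ for general $\xi$. So $C$ has rank at most one there. Since
\[
 {\textstyle\bigwedge^2}C=\pm\Delta_{234}\Delta_{345}\Delta_{567}\Delta_{678}\;v_8\otimes v_2,
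\]
$f$ is a multiple of one of these four frozen variables, say $\Delta$. Expand $\Theta/\Delta$ in $\B$. By Lemma~\ref{lem:ladder} we get $W=\Delta W_0$ for some $W_0\in\B$. By the same lemma, $W$ then has a vertex with legs $\{2,3\}$, $\{4,5\}$, $\{5,6\}$ or $\{7,8\}$. This contradicts \eqref{eq:forks}.\qed

\end{document}
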